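\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HY}{\mathrm{HY}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\DGR}{\mathrm{DGR}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\Imm}{\mathrm{Im}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\tx}{\widetilde{x}}
\newcommand{\ty}{\widetilde{y}}
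\newcommand{\CC}{\mathcal{C}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CE}{\mathcal{E}}

\title{Anticommuting differentials in HOMFLY-PT homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the reduced triply graded homology of every knot carries pairwise anticommuting differentials $d_N$, $N\in\Z$, which extend those of Rasmussen and have the degrees and the symmetry predicted by Dunfield, Gukov and Rasmussen. They belong to a larger anticommuting family, indexed by polynomials in two variables and defined for all links. This disproves a conjecture of Popovi\'c. We also show that Rasmussen's spectral sequences for $N=1$ and $N=-1$ are isomorphic.
\end{abstract}

\maketitle

\section{Introduction}

This note is about the differentials on the reduced triply graded Khovanov-Rozansky homology $\HHH(K)$ of a knot $K$ \cite{KR2,Kh}. In 2005 Dunfield, Gukov and Rasmussen \cite[Conjecture 3.1]{DGR} predicted that $\HHH(K)$ carries an operator $d_N$ for every integer $N$, subject to three axioms.
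\begin{itemize}
\item {\bf Grading.} In the gradings $(a,q,t_{\DGR})$, the degree of $d_N$ is $(-2,2N,-1)$ for $N>0$, $(-2,0,-3)$ for $N=0$, and $(-2,2N,2N-1)$ for $N<0$.
\item {\bf Anticommutativity.} One has $d_Md_N+d_Nd_M=0$ for all $M,N\in\Z$.
\item {\bf Symmetry.} There is an involution $\phi$ which preserves $a$, reverses $q$, and satisfies $\phi d_N=d_{-N}\phi$.
\end{itemize}

For $N>0$ Rasmussen \cite{Ras} constructed a spectral sequence $\CE(N)$ from $\HHH(K)$ to $\sll(N)$ homology, and proved that the first differentials $d_N$ of these sequences anticommute. By a different method he constructed one more spectral sequence $\CE(-1)$. Later Gorsky, Hogancamp and Mellit \cite{GHM} explained the symmetry of the vector space $\HHH(K)$ by an action of $\sll(2)=\langle E,H,F\rangle$.

Chandler and Gorsky \cite{CG} observed that $E$ commutes with $d_N$, so that $d_N$ is a highest weight vector in $\End(\HHH(K))$. Let $\sll(2)$ act on $\C[x,y]$ by $E=x\partial_y$ and $F=y\partial_x$, and put $\mm=(x,y)$. Their result says that there is a unique equivariant linear map
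$$
\mm\to\End(\HHH(K)),\quad f\mapsto d_f,\qquad\text{with}\quad d_{x^N}=d_N.
$$
Up to normalization, $d_{x^iy^j}$ is their operator $d_{i|j}$. The natural candidates for the remaining differentials are
\begin{equation}
\label{eq: negative}
d_{-N}=d_{y^N}\quad (N>0),\qquad d_0=d_{xy}.
\end{equation}

It was not known whether these operators anticommute, or even whether $d_0$ is a differential. The case of $d_1$ and $d_{-1}$ is treated in \cite{CG}, and the torus knots $T(n,n+1)$ are covered by the explicit formulas of Gorsky and Mellit \cite{GM}. For arbitrary knots, Popovi\'c \cite{Pop} recently proved that certain sums of anticommutators vanish, and conjectured that $d_{i|j}^2$ is not always zero. Oblomkov and Rozansky \cite{OR} have a family of differentials in their matrix factorization model, but to our knowledge it has not been identified with Rasmussen's.

Our first main result answers the question for all knots. It also applies to the $y$-ified homology $\HY(L)$ of links \cite{GH}, where $d_f$ is defined in the same way.

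\begin{theorem}
\label{thm: intro anti}
For all $f,g\in\mm$ we have
$$
d_fd_g+d_gd_f=0
$$
on $\HY(L)$ for every link $L$, and on $\HHH(K)$ for every knot $K$. In particular, $d_{i|j}^2=0$ for all $i,j$.
\end{theorem}

\begin{corollary}
\label{cor: intro DGR}
For every knot, Rasmussen's differentials together with the operators \eqref{eq: negative} satisfy the three axioms of \cite{DGR}.
\end{corollary}

The conjecture in \cite{DGR} has a second part, which says that the homology of $d_N$ is $\sll(N)$ homology for $N>0$ and knot Floer homology for $N=0$. We make no claim about that part.

Theorem \ref{thm: intro anti} does not follow formally from the $\sll(2)$ action. If $V_N$ denotes the polynomials of degree $N$, then Rasmussen's relation $d_Md_N+d_Nd_M=0$ controls only the top summand $V_{M+N}$ of $V_M\otimes V_N$. It does not determine $d_2d_{-1}+d_{-1}d_2$ or $d_0^2$. We reach the other summands by constructing an action of the current algebra $\gl(1|1)\otimes\C[x,y]$ in Theorem \ref{thm: current}. This action also provides the following operators.

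\begin{theorem}
\label{thm: intro J}
There are commuting operators $J_g$ on $\HHH(K)$, linear in $g\in\mm$, such that $[J_g,d_f]=-d_{gf}$. The operator $J_{x^iy^j}$ has $(q,a,t)$-degree $(2i-2j,0,4j)$.
\end{theorem}

In \cite{Pop} all the $d_{i|j}$ are combined into a complex over $\C[U,V]$, modeled on the full knot Floer complex. Theorem \ref{thm: intro J} determines its structure.

\begin{corollary}
\label{cor: intro Pop}
The complex of \cite{Pop} is isomorphic to $(\HHH(K)[U,V],\ Ud_1+Vd_{-1})$. It is a direct sum of squares and staircases in which every arrow has length one.
\end{corollary}

Finally, there are two operators which go by the name $d_{-1}$: the one in \eqref{eq: negative}, and the first differential of $\CE(-1)$. Our last result shows that they agree, and that the symmetry persists on all pages.

\begin{theorem}
\label{thm: intro pm}
For every knot $K$ there is an $\sll(2)$-invariant differential
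$$
\partial=Ud_1+Vd_{-1}+(\text{terms of higher degree in}\ U,V)
$$
on $\HHH(K)[U,V]$ whose specializations at $V=0$ and at $U=0$ give $\CE(1)$ and $\CE(-1)$ respectively. Consequently, the Weyl element of $SL(2)$ induces an isomorphism $\CE(1)\simeq\CE(-1)$.
\end{theorem}

Both main proofs rest on the idea of \cite{CG}: although $F$ has no formula on chain level, it is enough to commute things with $E$. For Theorem \ref{thm: intro anti} we write
$$
d_f=\sum_i f(\tx_i,\ty_i)\frac{\partial}{\partial\theta_i}
$$
using commuting operators $\tx_i,\ty_i$ on annular homology. Formulas of this shape were predicted in \cite{GORS,GNR}. The idea that the $\ty_i$ are Koszul dual to the odd variables in the derived trace of Soergel bimodules is due to Gorsky, Hogancamp and Wedrich \cite{GHW}; see also the work of Ho and Li \cite{HL}. What we add is a model in which $[E,\ty_i]$ can be computed.

\section{Differentials on reduced homology}
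\label{sec: reduced}

Here we fix conventions and derive the consequences of Theorems \ref{thm: intro anti} and \ref{thm: intro J}. The theorems themselves are proved in Section \ref{sec: annular}, which uses only Section \ref{sec: gradings} and Lemma \ref{lem: hw} from this section.

\subsection{Gradings}
\label{sec: gradings}

We work over $\C$, and brackets denote supercommutators. We use the gradings $(q,a,t)$ of \cite{Ras,CG}, together with
$$
\Delta=q+a+t,\qquad t_{\DGR}=\tfrac12(a-t).
$$
The operator $E$ has degree $(4,0,-4)$, and $H$ acts by $q/2$. The operator $d_{x^iy^j}$ has degree $(2i-2j,-2,4j)$, so it changes $t_{\DGR}$ by $-1-2j$.

Since $\HHH(K)$ is finite-dimensional, the $\Delta$-grading forces $d_f$ and $J_f$ to vanish on it for homogeneous $f$ of large degree. We may therefore allow $f$ to be a power series.

\subsection{Highest weight vectors and symmetry}

\begin{lemma}
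\label{lem: hw}
a) If a linear map between finite-dimensional representations of $\sll(2)$ commutes with $E$ and $H$, then it commutes with $F$.

b) The subspace $x^k\otimes V_l$ generates the representation $V_k\otimes V_l$.
\end{lemma}

\begin{proof}
The map in (a) is a highest weight vector of weight zero in a finite-dimensional representation, so it is invariant. For (b), the identity $Ff\otimes g=F(f\otimes g)-f\otimes Fg$ shows by induction on $j$ that the generated subrepresentation contains $F^jx^k\otimes V_l$.
\end{proof}

Let $w=\exp(F)\exp(-E)\exp(F)$ be the Weyl element. It sends $x\mapsto y$ and $y\mapsto -x$.

\begin{proof}[Proof of Corollary \ref{cor: intro DGR}]
The degrees were listed above, and anticommutativity is Theorem \ref{thm: intro anti}. Let $s$ act on $\HHH(K)$ by $(-1)^{\lfloor t/4\rfloor}$. It anticommutes with $E$ and $F$, so $sws=w^{-1}$ and $\phi=ws$ is an involution. Since $sd_{f(x,y)}s=d_{f(x,-y)}$, we get $\phi\, d_{f(x,y)}\,\phi=d_{f(y,x)}$.
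\end{proof}

\subsection{Multiplication by units}

For $g\in\mm$ the operator $J_g$ raises $\Delta$ and is therefore nilpotent. Theorem \ref{thm: intro J} gives
\begin{equation}
\label{eq: units}
\exp(J_g)\,d_f\,\exp(-J_g)=d_{e^{-g}f}.
\end{equation}
Let $h(f)$ denote the dimension of the homology of $d_f$ on $\HHH(K)$.

\begin{proposition}
\label{prop: ranks}
a) For every polynomial $g$ we have $h(gf)\ge h(f)$, with equality if $g(0,0)\neq0$.

b) We have $h(x^iy^j)\le h(x^{i+j})$.

c) The sum of the absolute values of the coefficients of the Alexander polynomial is at most $h(xy)$.
\end{proposition}

\begin{proof}
The equality in (a) follows from \eqref{eq: units}. The function $h$ is upper semicontinuous, so the inequality follows by letting $\epsilon\to0$ in $(g+\epsilon)f$. For (b), note that $h$ is invariant under $SL(2)$ and rescaling, and let $\epsilon\to0$ in $x^i(x+\epsilon y)^j$. For (c), note that $d_0$ preserves $q$ and has odd $t_{\DGR}$-degree. The Euler characteristic of its homology is then the HOMFLY-PT polynomial at $a=1$.
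\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: intro Pop}]
The differential in \cite{Pop} is $\sum U^iV^jd_{i|j}$, with the normalization
$$
d_{i|j}=\frac{1}{j!}\mathrm{ad}_F^j(d_{i+j})=\binom{i+j}{j}d_{x^iy^j}.
$$
It equals $d_{\ell/(1-\ell)}$ for $\ell=Ux+Vy$. Equation \eqref{eq: units} with $g=-\log(1-\ell)$ conjugates it to $d_\ell=Ud_1+Vd_{-1}$. The conjugation preserves the gradings of \cite{Pop}, in which all the operators $d_{\ell^k}$ have the same degree.

Now decompose $\HHH(K)$ as a graded module over the exterior algebra on $d_1,d_{-1}$. An indecomposable module with $d_1d_{-1}\neq0$ is free, and gives a square. By Kronecker's classification of pencils, any other indecomposable is either a zigzag of odd dimension, which gives a staircase, or has even dimension. In the latter case the rank of $d_\ell$ drops at one point $[U:V]\in\mathbb{P}^1$. But $SL(2)$ acts transitively on $\mathbb{P}^1$, so the rank of $d_\ell$ on $\HHH(K)$ is constant and such summands do not occur.
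\end{proof}

\section{Annular homology and the current algebra}
\label{sec: annular}

We first recall the definitions of $d_N$ and $E$. Then we realize HOMFLY-PT homology as a summand of annular homology tensored with an exterior algebra, and construct the operators $\ty_i$.

\subsection{Soergel bimodules and Rasmussen differentials}

Let $R=\C[x_1,\ldots,x_n]$, and let $\Lambda$ be the exterior algebra on $\theta_1,\ldots,\theta_n$. The degrees of $x_i$ and $\theta_i$ are $(2,0,0)$ and $(0,2,0)$. We write $x_i$ and $x'_i$ for the left and right actions on a Soergel bimodule $B$. These agree on symmetric polynomials. The Hochschild cohomology $\HH(B)=\Ext^*(R,B)$ is the homology of
$$
(B\otimes\Lambda,\delta),\qquad \delta=\sum_i(x_i-x'_i)\theta_i.
$$
Let $h_N$ be the complete symmetric polynomial. The operator
\begin{equation}
\label{eq: dN}
d_N=\frac{1}{N+1}\sum_ih_N(x_i,x'_i)\frac{\partial}{\partial\theta_i}
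\end{equation}
anticommutes with $\delta$, so it is a natural endomorphism of the functor $\HH$. It induces Rasmussen's differential and his spectral sequence, see \cite[Section 3]{BGHW}.

Differentials in complexes of bimodules have degree $(0,0,2)$. We use the Koszul sign rule, so they anticommute with $\theta_i$ and $\partial/\partial\theta_i$.

\subsection{$y$-ification and the action of $\sll(2)$}
\label{sec: y}

Let $L$ be the closure of a braid $\beta$ on $n$ strands, with Rouquier complex $T_\beta$. We follow \cite[Section 2.1]{GM}. Choose a shortest factorization of the inverse permutation of $\beta$ into transpositions $(i\ j)$. Let $X$ be the tensor product of $T_\beta$ with the corresponding complexes $[R\xrightarrow{x_i-x_j}R]$. It is a bounded complex of Soergel bimodules. Let $y_1,\ldots,y_n$ be variables of degree $(-2,0,4)$.

\begin{theorem}[\cite{GH,GHM}]
\label{thm: GHM}
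The complex $X$ has supercommuting bimodule endomorphisms $\xi_i$ and $u$, of degrees $(2,0,-2)$ and $(4,0,-4)$, such that
$$
[d,\xi_i]=x_i-x'_i,\qquad [d,u]=\sum_i(x_i+x'_i)\xi_i,
$$
and the following holds. Put
$$
D=d+\sum_iy_i\xi_i,\qquad E=\frac12\Big(u+\sum_i(x_i+x'_i)\frac{\partial}{\partial y_i}\Big).
$$
Then $\HY(L)$ is the homology of $(\HH(X)[y_1,\ldots,y_n],D)$, and the operators $E$ and $H=q/2$ extend to an action of $\sll(2)$ on it.
\end{theorem}

The part of $\HY(L)$ with fixed $a$ and $\Delta$ is finite-dimensional and preserved by $\sll(2)$. All our operators are sums of homogeneous ones, so Lemma \ref{lem: hw} applies to them.

\begin{remark}
Popovi\'c \cite{Pop} points out that the formula for $E$ does not descend to the quotient in which the $y_i$ are identified along link components. The model above takes no such quotient.
\end{remark}

Suppose now that $L=K$ is a knot, and let $\bar x,\bar y,\bar\theta$ be the averages of the $x_i,y_i,\theta_i$. The complex computing $\HY(K)$ is the tensor product of $\C[\bar x,\bar y,\bar\theta]$ with its own quotient by these three elements, and
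\begin{equation}
\label{eq: reduced}
\HHH(K)=\HY(K)/(\bar x,\bar y,\bar\theta)\HY(K),
\end{equation}
see \cite{GH,GM}. Each $x_i$ acts on $\HY(K)$ as $\bar x$. The submodule in \eqref{eq: reduced} is preserved by $\sll(2)$ and by $d_N$, and the induced operators on $\HHH(K)$ are the ones from the introduction.

\subsection{Annular evaluation}

The {\bf horizontal trace} $\Tr$ of the Soergel category has Soergel bimodules as objects. A morphism from $B$ to $B'$ is represented by a bimodule map $\varphi:Z\otimes B\to B'\otimes Z$, where $Z$ is a Soergel bimodule. The relations allow one to move a map $Z'\to Z$ from one side of $\varphi$ to the other.

\begin{theorem}[\cite{EL,GW}, see also {\cite[Section 1]{GHW}}]
\label{thm: trace}
We have $\End_{\Tr}(R)=R\rtimes S_n$, where the subalgebra $R$ consists of the bimodule endomorphisms of $R$. Every object of $\Tr$ is a direct summand of a finite sum of shifted copies of $R$.
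\end{theorem}

The functor $\HH$ extends to $\Tr$, compare \cite{QRS}. Indeed, the Soergel category is pivotal \cite{EK}, and $\varphi$ sends $c\in\Ext^*(R,B)$ to the composition
\begin{equation}
\label{eq: trace action}
R\to Z\otimes Z^\vee\xrightarrow{1\otimes c\otimes1}Z\otimes B\otimes Z^\vee\xrightarrow{\varphi\otimes1}B'\otimes Z\otimes Z^\vee\to B'.
\end{equation}

Define $\ch(B)=\Hom_{\Tr}(R,B)$. This is a right module over $R\rtimes S_n$, and we write $\tx_i$ for the action of $x_i\in R$. In other words, $\tx_i$ is right multiplication on $Z$.

Let $\gl(1|1)$ be the endomorphisms of the exterior algebra in one variable $\theta$, with basis $1,\theta,\partial_\theta,\theta\partial_\theta$. For $\gamma\in\gl(1|1)$, let $\gamma_i$ be the operator on $\Lambda$ obtained by replacing $\theta$ with $\theta_i$.

\begin{proposition}
\label{prop: summand}
There are graded maps
$$
\HH(B)\xrightarrow{\ j\ }\ch(B)\otimes\Lambda\xrightarrow{\ \pi\ }\HH(B),
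$$
natural in $B$, with $\pi j=1$ and the following properties.

a) The idempotent $j\pi$ commutes with $\gamma[k]=\sum_i\tx_i^{\,k}\gamma_i$ for all $\gamma$ and all $k\ge0$.

b) We have $\pi\,\partial_\theta[N]\,j=d_N$, and $\pi\,\theta[k]\,j$ is multiplication by $\sum_ix_i^k\theta_i$.
\end{proposition}

\begin{proof}
The evaluation map $\ch(B)\otimes_{R\rtimes S_n}\HH(R)\to\HH(B)$ is natural on $\Tr$ and is an isomorphism for $B=R$. By Theorem \ref{thm: trace} it is an isomorphism for all $B$. Since $\HH(R)=R\otimes\Lambda$, this identifies $\HH(B)$ with the $S_n$-coinvariants of
$$
\ch(B)\otimes_R\HH(R)=\ch(B)\otimes\Lambda.
$$
Let $\pi$ be the projection, and let $j$ be the section given by averaging.

The maps \eqref{eq: trace action} are linear over $R^{S_n}$. By Theorem \ref{thm: trace} again, $\HH(B)$ is torsion free over $R^{S_n}$. So it embeds in $\KK\otimes_R\HH(B)$, where $\KK$ is the fraction field of $R$. The bimodule $\KK\otimes_RB$ is a direct sum of bimodules $\KK_\sigma$, in which the right action is twisted by $\sigma\in S_n$. Only the summands with $\sigma=1$ contribute to $\HH$. If $B^{1}$ is their sum, then
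$$
\KK\otimes_R\HH(B)=B^1\otimes\Lambda.
$$
The operators $\sum_ix_i^k\gamma_i$ act on this space, and \eqref{eq: dN} becomes $\sum_ix_i^N\partial/\partial\theta_i$.

Decompose $Z$ in \eqref{eq: trace action} in the same way. Conjugation by $\KK_\sigma$ permutes the $x_i$ and the $\theta_i$ simultaneously. So \eqref{eq: trace action} has the form $\sum_\sigma\varphi_\sigma\otimes\sigma$, where $\varphi_\sigma$ is $\sigma$-semilinear over $\KK$. Such a map commutes with $\sum_ix_i^k\gamma_i$. Applying this to the endomorphisms of $R$, we see that $\gamma[k]$ commutes with $S_n$, which proves (a). Applying it to the morphisms from $R$ to $B$, we get $\pi\,\gamma[k]=(\sum_ix_i^k\gamma_i)\pi$, which proves (b).
\end{proof}

\subsection{The operators $\ty_i$: definition}

Let $Z_0$ be the direct sum of the indecomposable Soergel bimodules, and put
$$
A=\End(Z_0),\qquad M(B)=\Hom(Z_0,B\otimes Z_0),
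$$
where maps of all degrees are allowed. Then $M(B)$ is an $A$-bimodule. Every $Z$ is a summand of a sum of shifts of $Z_0$, so $\ch(B)=M(B)/[A,M(B)]$.

Left and right multiplication on $Z_0$ give central elements $l_i,r_i\in A$ with $\sum l_i^2=\sum r_i^2$. Put $S=\C[r_1,\ldots,r_n]$. The two actions of $r_i$ on $M(B)$ coincide and induce $\tx_i$ on $\ch(B)$. Hence $M(B)$ is a module over $A^{\mathrm{rel}}=A\otimes_SA^{\mathrm{op}}$. The two actions of $l_i$ on $M(B)$ are the maps induced by the endomorphisms $x_i$ and $x'_i$ of $B$.

\begin{lemma}
\label{lem: Tor}
We have $\Tor_k^{A^{\mathrm{rel}}}(A,M(B))=0$ for $k>0$.
\end{lemma}

\begin{proof}
We use the following results of Soergel \cite{Soe1,Soe2}. The graded $S$-modules $A$ and $M(B)$ are free of finite rank. Right modules over $\bar A=A/(r_1,\ldots,r_n)$ form the principal block of category $\mathcal{O}$ for $\sll(n)$. The bimodule $\bar M=M(B)/(r_1,\ldots,r_n)$ is obtained from $\bar A$ by applying a projective functor $\Theta$ to the right module structure.

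The bar complex over $S$ which computes our $\Tor$ groups consists of graded free $S$-modules of finite rank. By the graded Nakayama lemma, it suffices to show that the Hochschild homology of $\bar A$ with coefficients in $\bar M$ vanishes in positive degrees.

The algebra $\bar A$ is quasi-hereditary \cite{CPS}. As a bimodule it is therefore filtered by products $P_\lambda\otimes P'_\lambda$, where $P_\lambda$ and $P'_\lambda$ denote the standard left and right modules. The functor $\Theta$ is exact and sends Verma modules to modules with a Verma flag. Hence $\bar M$ is filtered by bimodules $P_\lambda\otimes P'_\mu$. The $k$-th Hochschild homology of such a bimodule is
$$
\Tor_k^{\bar A}(P'_\mu,P_\lambda)=\Ext^k_{\bar A}(P'_\mu,P_\lambda^*)^*.
$$
This vanishes for $k>0$, because $P'_\mu$ is standard and $P_\lambda^*$ is costandard.
\end{proof}

By Lemma \ref{lem: Tor}, any free resolution of $A$ over $A^{\mathrm{rel}}$ gives a resolution of the functor $\ch$. We choose one which carries the homotopies we need.

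\begin{proposition}
\label{prop: resolution}
There is a linear functor $\CN$ from Soergel bimodules to complexes, with a natural quasi-isomorphism $\varepsilon:\CN(B)\to\ch(B)$. It has natural endomorphisms $\tx_i,\ty_i,\omega_i,v$, of the same degrees as $x_i,y_i,\xi_i,u$, such that
$$
[d,\omega_i]=x_i-x'_i,\qquad[d,v]=\sum_i(x_i+x'_i)\omega_i,\qquad[\ty_i,v]=2\tx_i.
$$
All other brackets among these operators and $d$ vanish. Moreover, $\varepsilon\tx_i=\tx_i\varepsilon$ and $\varepsilon\omega_i=\varepsilon v=0$.
\end{proposition}

\begin{proof}
In $A\otimes_\C A^{\mathrm{op}}$, write $x_i,x'_i$ for the two copies of $l_i$, and $r_i,r'_i$ for the two copies of $r_i$. Form a dg algebra $\mathcal{D}$ by adjoining supercentral generators $\omega_i,\eta_i$ of homological degree 1 and $v_0$ of homological degree 2, with
$$
d\omega_i=x_i-x'_i,\quad d\eta_i=r_i-r'_i,\quad dv_0=\sum_i(x_i+x'_i)\omega_i-\sum_i(r_i+r'_i)\eta_i.
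$$
We have $d^2v_0=0$ because $\sum l_i^2=\sum r_i^2$. The bimodule $A$ is a dg module over $\mathcal{D}$ on which the new generators act by zero. Let $\mathcal{P}\to A$ be a graded semifree resolution over $\mathcal{D}$, supported in nonnegative homological degrees.

Consider the commutative dg algebras
$$
\mathcal{K}=\C[r_i,r'_i,\eta_i]\subset\mathcal{D},\qquad\mathcal{K}'=S[\eta_i,z_i],
$$
where in $\mathcal{K}'$ we set $d\eta_i=0$ and $dz_i=\eta_i$. Both have homology $S$, and the map $\mathcal{K}\to\mathcal{K}'$ which identifies $r'_i$ with $r_i$ is a quasi-isomorphism. Since $A$ is free over $S$, the filtration by degree in $\omega_i,v_0$ shows that $\mathcal{D}$ is semifree over $\mathcal{K}$. Therefore
$$
\mathcal{P}\to\mathcal{P}'=\mathcal{P}\otimes_{\mathcal{K}}\mathcal{K}'
$$
is a quasi-isomorphism. The terms of $\mathcal{P}'$ are free over $A^{\mathrm{rel}}$, so $\mathcal{P}'$ is a free resolution of $A$ over this algebra. Define
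$$
\CN(B)=\mathcal{P}'\otimes_{A^{\mathrm{rel}}}M(B).
$$
By Lemma \ref{lem: Tor}, the augmentation $\varepsilon$ onto $H_0=\ch(B)$ is a quasi-isomorphism. Finally, put
$$
\tx_i=r_i,\qquad\ty_i=\frac{\partial}{\partial z_i},\qquad v=v_0+2\sum_ir_iz_i.
$$
The operator $\ty_i$ is a $\mathcal{K}$-linear chain map of $\mathcal{K}'$, so it acts on $\mathcal{P}'$ and commutes with $\mathcal{D}$. The terms with $\eta_i$ cancel in $dv$, and all the stated brackets follow. The operators $\omega_i$ and $v$ raise homological degree, so $\varepsilon$ kills their images.
\end{proof}

\subsection{The operators $\ty_i$: properties}

Let $W$ be the homology of $(\ch(X)[y_1,\ldots,y_n],D)$. This is a complex since $x_i=x'_i$ on $\ch(B)$. The operators $\tx_i$ act on $W$, and so does $E$, by the formula in Theorem \ref{thm: GHM}. We will not need an action of $F$ on $W$.

\begin{lemma}
\label{lem: Ey}
There are operators $\ty_i$ of degree $(-2,0,4)$ on $W$ which commute with each other and with all $\tx_k$. They satisfy
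$$
[E,\tx_i]=0,\qquad[E,\ty_i]=\tx_i.
$$
\end{lemma}

\begin{proof}
Let $\CN(X)$ be the total complex, with differential $d$. Since $X$ is bounded, $\varepsilon:\CN(X)\to\ch(X)$ is a quasi-isomorphism. Let $\widehat\CN$ be the span of the homogeneous formal power series in $y_1,\ldots,y_n$ with coefficients in $\CN(X)$. Define on it
$$
\widehat D=d+\sum_iy_i(\xi_i-\omega_i),\qquad
\widehat E=\frac12\Big(u-v+\sum_i(x_i+x'_i)\frac{\partial}{\partial y_i}\Big).
$$
By naturality, the operators of Proposition \ref{prop: resolution} supercommute with $\xi_i$ and $u$. We have
$$
[d,\xi_i-\omega_i]=0,\qquad[d,u-v]=\sum_i(x_i+x'_i)(\xi_i-\omega_i),
$$
so $\widehat D^2=0$ and $[\widehat D,\widehat E]=0$.

A homogeneous power series with coefficients in the bounded complex $\ch(X)$ is a polynomial. So $\varepsilon$ extends to a map $\widehat\CN\to\ch(X)[y_1,\ldots,y_n]$, which takes $\widehat D,\widehat E,\tx_i$ to $D,E,\tx_i$. The filtrations by powers of $(y_1,\ldots,y_n)$ are complete in each degree, and $\varepsilon$ is a quasi-isomorphism on the associated graded complexes. Hence $W$ is the homology of $\widehat\CN$.

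The operators $\tx_i,\ty_i$ are commuting chain maps of $\widehat\CN$. We have $[\widehat E,\tx_i]=0$ and $[\widehat E,\ty_i]=\frac12[\ty_i,v]=\tx_i$.
\end{proof}

Being natural, the maps $\pi$ and $j$ induce maps between $\HY(L)$ and $W\otimes\Lambda$ which commute with $E$. For $\gamma\in\gl(1|1)$ and $f\in\C[x,y]$ define
$$
\rho(\gamma\otimes f)=\pi\Big(\sum_if(\tx_i,\ty_i)\gamma_i\Big)j\in\End(\HY(L)).
$$

\begin{theorem}
\label{thm: current}
The map $\rho$ is an $\sll(2)$-equivariant representation of the Lie superalgebra $\gl(1|1)\otimes\C[x,y]$. We have $\rho(\partial_\theta\otimes f)=d_f$ for $f\in\mm$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem: Ey},
$$
[E,\rho(\gamma\otimes f)]=\rho(\gamma\otimes x\partial_yf).
$$
Also $\rho(\gamma\otimes x^iy^j)$ has weight $i-j$. By Lemma \ref{lem: hw}(a), the map $\rho$ is equivariant. By Proposition \ref{prop: summand}(b) it sends $\partial_\theta\otimes x^N$ to $d_N$, so it sends $\partial_\theta\otimes f$ to $d_f$.

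Fix homogeneous $\gamma,\gamma'$ and consider the equivariant map
$$
f\otimes g\mapsto[\rho(\gamma\otimes f),\rho(\gamma'\otimes g)]-\rho([\gamma,\gamma']\otimes fg).
$$
The operators $\sum_if(\tx_i,\ty_i)\gamma_i$ on $W\otimes\Lambda$ satisfy the relations of the current algebra, since the $\tx_i,\ty_i$ commute. For $f=x^k$ such an operator commutes with $j\pi$, by Proposition \ref{prop: summand}(a). So our map vanishes on $x^k\otimes V_l$, and by Lemma \ref{lem: hw}(b) it vanishes identically.
\end{proof}

The representation $\rho$ depends on the braid; for instance, $\rho(1\otimes1)=n$. The operators $d_f$ are determined by the $d_N$ and the $\sll(2)$ action alone.

\begin{proof}[Proof of Theorems \ref{thm: intro anti} and \ref{thm: intro J}]
The relation $[\partial_\theta,\partial_\theta]=0$ gives Theorem \ref{thm: intro anti} on $\HY(L)$, and hence on the quotient \eqref{eq: reduced}.

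Put $J_g=\rho(\theta\partial_\theta\otimes g)$. These operators commute, and $[\theta\partial_\theta,\partial_\theta]=-\partial_\theta$ gives $[J_g,d_f]=-d_{gf}$. It remains to check that $J_g$ preserves the submodule in \eqref{eq: reduced}. By equivariance we may take $g=x^k$. Then $J_g$ comes from a natural endomorphism of $\HH$, so it commutes with $\bar x$ and $\bar y$. By Proposition \ref{prop: summand}(b), on $\HY(K)$ we have
$$
[J_{x^k},\bar\theta]=\frac1n\sum_ix_i^k\theta_i=\bar x^k\bar\theta,
$$
as required.
\end{proof}

The construction is also compatible with the higher differentials. The $y$-ified Rasmussen spectral sequence \cite{CG,BGHW} is that of $(\HH(X)[y_1,\ldots,y_n],D+d_N)$, filtered by $a$-degree.

\begin{proposition}
For every $N>0$ and $f\in\mm$, the operator $d_f$ acts on all pages of the $y$-ified Rasmussen spectral sequence and anticommutes with all its differentials.
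\end{proposition}

\begin{proof}
Add $\partial_\theta[N]$ to the differentials of $\widehat\CN\otimes\Lambda$ and $\ch(X)[y_1,\ldots,y_n]\otimes\Lambda$. Then $\varepsilon,\pi,j$ are filtered chain maps. The map $\varepsilon$ is an isomorphism on the first page, hence on all later pages. The odd operator $\sum_if(\tx_i,\ty_i)\partial/\partial\theta_i$ on $\widehat\CN\otimes\Lambda$ anticommutes with $\widehat D+\partial_\theta[N]$, so it acts on the spectral sequence. Composing with $\varepsilon^{-1}j$ and $\pi\varepsilon$ gives the result.
\end{proof}

\section{The spectral sequences for $N=\pm1$}
\label{sec: pm}

We now prove Theorem \ref{thm: intro pm}. We put both spectral sequences into one family over the plane, check that $E$ acts on this family, and apply the highest weight argument to its differential.

\subsection{A complex over $\C[U,V]$}

Let $\beta$ close to a knot $K$, and let $\CT_0$ be the quotient of $T_\beta\otimes\Lambda$ by $\bar x$ and $\bar\theta$. Rasmussen's two spectral sequences have the following descriptions, up to sign conventions.
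\begin{itemize}
\item $\CE(1)$ is the spectral sequence of $(H(\CT_0,\delta),\ d+d_1)$, filtered by $a$-degree.
\item $\CE(-1)$ is the spectral sequence of the bicomplex $(\CT_0,\delta,d)$ which takes the homology of $\delta$ first. It is renumbered to start at $\HHH(K)$.
\end{itemize}
Rasmussen resolves the terms of $T_\beta$ where we resolve $R$, and this gives the same spectral sequences. He also reduces at a marked edge. This agrees with setting $\bar x=0$, because $d$, $\delta$ and the reduced $d_1$ are unchanged by a simultaneous translation of the variables.

Let $\CT$ be the quotient of $X\otimes\Lambda\otimes\C[y_1,\ldots,y_n]$ by $\bar x,\bar y,\bar\theta$. The operators $\delta,D,E,d_1$ and $\kappa=\sum_iy_i\,\partial/\partial\theta_i$ act on $\CT$. Their only nonzero brackets are given by
\begin{equation}
\label{eq: brackets}
D^2=[\delta,\kappa]=\sum_iy_i(x_i-x'_i),\qquad[E,\kappa]=d_1.
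\end{equation}
Let $U$ and $V$ have degrees $(-2,2,2)$ and $(2,2,-2)$. We let $\sll(2)$ act on $\C[U,V]$ so that $Ux+Vy$ is invariant; thus $E$ acts by $-V\partial_U$. Define
$$
\CC=\{c\in\CT[U,V]:\ \delta c\in V\CT[U,V]\},\qquad Q=D-V^{-1}\delta+Ud_1+V\kappa.
$$
If $\CT'$ is a graded complement to $\Ker\,\delta$, then $\CC=(\Ker\,\delta\oplus V\CT')[U,V]$, so $\CC$ is free over $\C[U,V]$. Modulo $V$, the element $Qc$ is again killed by $\delta$. So $Q$ preserves $\CC$, and it has degree $(0,0,2)$. The operator $E-V\partial_U$ preserves $\CC$ as well. By \eqref{eq: brackets},
\begin{equation}
\label{eq: EQ}
Q^2=0,\qquad[E-V\partial_U,Q]=0.
\end{equation}

A graded complex of free $\C[U]$-modules is the Rees complex of the filtered complex obtained by setting $U=1$. So it determines a spectral sequence, which is invariant under graded quasi-isomorphisms. The same applies to $\C[V]$.

\begin{lemma}
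\label{lem: axes}
a) The homology of $\CC/(U,V)\CC$ is $\HHH(K)$, and $E-V\partial_U$ induces $E$ on it.

b) The spectral sequences of $\CC/V\CC$ and $\CC/U\CC$ are $\CE(1)$ and $\CE(-1)$.
\end{lemma}

\begin{proof}
Sending $c$ to the class of $c|_{V=0}$ defines a surjective chain map
\begin{equation}
\label{eq: mod V}
\CC/V\CC\to\big(H(\CT,\delta)[U],\ D+Ud_1\big).
\end{equation}
Its kernel is $(\Imm\,\delta\oplus V\CT')[U]$. The component of $Q$ from the second summand to the first is the isomorphism $-V^{-1}\delta$, so the kernel is contractible over $\C[U]$. Setting $U=0$ and using \eqref{eq: reduced}, we get (a).

For (b), we first remove the variables $y_i$. Let $\CC_0$ be defined as $\CC$ with $\CT_0$ in place of $\CT$, and give it the differential $Q_0=d-V^{-1}\delta+Ud_1$. The $n-1$ Koszul factors of $X$ contribute odd variables $e_1,\ldots,e_{n-1}$, so
$$
\CC=\CC_0\otimes\C[e_1,\ldots,e_{n-1},y_1,\ldots,y_n]/(\bar y).
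$$
We have $Q=Q_0+\sum_s\lambda_s\,\partial/\partial e_s$ up to terms which raise the total degree in $e,y$. Each $\lambda_s$ is a difference of two of the $y_i$. The $\lambda_s$ form a basis of the linear forms modulo $\bar y$, since the transpositions in a shortest factorization of an $n$-cycle form a tree.

The filtration by total degree in $e,y$ is finite in each tridegree. All its graded pieces of positive degree are acyclic, by exactness of the Koszul complex of the $\lambda_s$. So the projection $\CC\to\CC_0$ is a quasi-isomorphism, and the same holds modulo $U$ or $V$.

The analogue of \eqref{eq: mod V} for $\CC_0$ shows that $\CC_0/V\CC_0$ gives $\CE(1)$. The part of $\CC_0/U\CC_0$ of a fixed $a$-degree is the canonical truncation $\tau_{\le m}$ of $\CT_0$ with respect to $\delta$, with differential $d-\delta$. The filtration by these truncations is the d\'ecalage of the filtration by homological degree in $T_\beta$. By \cite[1.3.3--1.3.4]{Del}, its spectral sequence is that of the bicomplex from the second page on, which is $\CE(-1)$.
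\end{proof}

\subsection{Invariance of the differential}

\begin{proof}[Proof of Theorem \ref{thm: intro pm}]
The complex $\CC$ is graded and free over $\C[U,V]$, and its $a$-degrees are bounded below. So it is the direct sum of a contractible complex and a minimal one. By Lemma \ref{lem: axes}(a) the minimal summand has the form $(\HHH(K)[U,V],\partial)$, where $\partial$ has no constant term.

Let $E'$ be the component of $E-V\partial_U$ from the minimal summand to itself. It commutes with $\partial$ by \eqref{eq: EQ}. It also satisfies $[E',U]=-V$ and $[E',V]=0$. Let $E_0=E-V\partial_U$ denote the raising operator of the tensor product representation $\HHH(K)\otimes\C[U,V]$. By Lemma \ref{lem: axes}(a),
$$
E'=E_0+b_1+b_2+\ldots,\qquad b_k\in\End(\HHH(K))\otimes\C[U,V]_k,
$$
where the subscript denotes polynomial degree.

Let $b_k$ be the first nonzero correction. It is a vector of weight 2 in a finite-dimensional representation of $\sll(2)$. Hence $b_k=[E_0,g]$ for some $g$ in the same space, which we may take of degree $(0,0,0)$. Conjugating $E'$ and $\partial$ by $1+g$ removes $b_k$ and creates only corrections of higher order. This process stops, because the coefficients of $b_k$ lower the $a$-degree on $\HHH(K)$ by $2k$.

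So we may assume that $\partial$ commutes with $E_0$. It has weight zero, so it is $\sll(2)$-invariant, as in Lemma \ref{lem: hw}(a). The coefficient of $U$ in $\partial$ is $d_1$ by \eqref{eq: mod V}, and invariance forces the coefficient of $V$ to be $[F,d_1]=d_{-1}$. By Lemma \ref{lem: axes}(b), the two specializations give $\CE(\pm1)$. The Weyl element $w$ preserves $\partial$ and exchanges $U$ and $V$ up to sign, so it identifies them.
\end{proof}

\section{Examples}
\label{sec: examples}

\subsection{Example: $T(3,4)$}

The homology $\HHH(T(3,4))$ has dimension 11, and $d_2$ has rank 3 \cite{GM}. So $h(x^2)=5$. The Alexander polynomial $q^6-q^4+1-q^{-4}+q^{-6}$ has five terms, and Proposition \ref{prop: ranks} gives $5\le h(xy)\le h(x^2)=5$. Therefore the homology of $d_0$ has exactly one generator in each of the $q$-degrees $0,\pm4,\pm6$. This matches knot Floer homology.

\subsection{Example: $11n_{135}$}

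The computation of $\CE(2)$ for this knot in \cite[Section 4.2]{CG} ends with two possibilities. The new relations decide between them. We need four of the classes named there:
\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
class & $b$ & $z$ & $k$ & $\beta$\\
\hline
$(q,a,\Delta)$ & $(0,8,2)$ & $(0,4,2)$ & $(-4,6,4)$ & $(-4,2,4)$\\
\hline
\end{tabular}
\end{center}
Up to nonzero scalars, the formulas in \cite{CG} give
$$
z=d_1d_{-1}b,\qquad\beta=d_1d_{-1}k,\qquad d_2b=E^2k.
$$
They leave open whether $E^2\beta$ is the image of $z$ under $d_2$, or is killed by a higher differential.

By Theorem \ref{thm: intro anti}, the product $d_1d_{-1}$ commutes with $d_2$. It also commutes with $E$, since $[E,d_1d_{-1}]=d_1^2=0$. Hence
$$
d_2z=d_1d_{-1}d_2b=E^2d_1d_{-1}k=E^2\beta.
$$
So the first possibility holds, and the homology of $d_2$ is the reduced Khovanov homology of $11n_{135}$.

\end{document}
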